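# Approximate counting for spin glasses up to the static transition and the de Almeida–Thouless line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give deterministic algorithms that approximate a spin-glass partition function to relative error $\varepsilon$, with probability $1-\delta$ over the disorder, in $\mathrm{poly}(n,1/\varepsilon,1/\delta)$ operations. The first covers every zero-field mixed $p$-spin model, Ising or spherical, throughout the replica-symmetric phase. The second covers the Sherrington–Kirkpatrick model with a constant external field throughout the open de Almeida–Thouless region.

## 1. Results

Fix real numbers $\gamma_2,\dots,\gamma_P$, not all zero. Let $G$ be an array of independent standard Gaussians. For $x\in\mathbb R^n$ put
$$H(x)=\sum_{p=2}^P\frac{\gamma_p}{n^{(p-1)/2}}\sum_{i_1,\dots,i_p}G_{i_1\dots i_p}x_{i_1}\cdots x_{i_p},\qquad Z(\beta,h)=2^{-n}\sum_{\sigma\in\{\pm1\}^n}e^{\beta H(\sigma)+h\sum_i\sigma_i}.$$
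Then $\mathbb EH(x)H(x')=n\xi(R)$, where $\xi(t)=\sum_p\gamma_p^2t^p$ and $R=\langle x,x'\rangle/n$. The Sherrington–Kirkpatrick (SK) model has $P=2$ and $\gamma_2=1/\sqrt2$.

Let $I(t)=\frac{1+t}2\log(1+t)+\frac{1-t}2\log(1-t)$. The second-moment threshold and the static threshold are
$$\beta_{\rm 2nd}^2=\inf_{0<t\le1}\frac{I(t)}{\xi(t)},\qquad \beta_c=\sup\Big\{\beta\ge0:\ \tfrac1n\mathbb E\log Z(\beta,0)\to\tfrac12\beta^2\xi(1)\Big\}.$$
The replica-symmetric phase is $\beta<\beta_c$. One has $\beta_{\rm 2nd}\le\beta_c$, and the inequality is strict in general.

For SK with $\beta,h>0$, let $q$ be the unique solution of $q=\mathbb E\tanh^2(h+\beta\sqrt q\,g)$, where $g\sim N(0,1)$. Put
$$\alpha=\beta^2\,\mathbb E\cosh^{-4}(h+\beta\sqrt q\,g).$$
Replica symmetry holds exactly in the de Almeida–Thouless (AT) region $\alpha\le1$ [10, 11].

### Best previous results

- Bencs, Huang, Lee, Liu and Regts [2] gave quasipolynomial algorithms for Ising and spherical models with $h=0$ and $\beta<\beta_{\rm 2nd}$.
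- Harbuzova, Lepsveridze, Majid and Moitra [1] obtained $\mathrm{poly}(n,1/\varepsilon,1/\delta)$ time for Ising models in the same range. Their failure probability is $\delta+\zeta_n$, where $\zeta_n=o(1)$ comes from a zero-freeness theorem.
- Schmidhuber and Zlokapa [3] reached $\beta_c$ at $h=0$ for SK and for Ising mixtures with $\gamma_2=0$. Their error and failure probability are any fixed inverse powers of $n$.
- Wu [4] allowed vanishing fields $|h|=O(n^{-1/4})$ and non-Gaussian disorder, for $\beta<\beta_{\rm 2nd}$, for SK and for mixtures with $\gamma_2=0$.
- Markov chains give a randomized route for SK. They are known to be efficient for $h=0$ and $\beta<1$ [5, 6], for arbitrary fields when $\beta<1/2$ [7] (see also [8]), and for sufficiently large $h$ [9].

### New results

As in [1], arithmetic operations, comparisons and elementary functions have unit cost. Constants depending on the fixed parameters are built into the algorithms.

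**Theorem 1.** *Fix any mixture $\xi$ and $0<\beta_*<\beta_c$. There are a constant $C$ and a deterministic algorithm with the following property. For all $n$ and all $\varepsilon,\delta\in(0,1/2)$, it evaluates an estimator $\widehat Z(\beta)$ in $(n/(\varepsilon\delta))^C$ operations, and*
$$\mathbb P\Big[\sup_{|\beta|\le\beta_*}\Big|\frac{\widehat Z(\beta)}{Z(\beta,0)}-1\Big|\le\varepsilon\Big]\ge1-\delta .$$
*The same holds for the spherical model, in which $\sigma$ is uniform on the sphere of radius $\sqrt n$, with $\beta_c$ defined for that model.*

**Theorem 2.** *Consider the SK model and fix $\beta,h>0$ with $\alpha<1$. There are a constant $C$ and a deterministic algorithm with the following property. For all $n$ and all $\varepsilon,\delta\in(0,1/2)$, it computes $\widehat Z$ in $(n/(\varepsilon\delta))^C$ operations, and*
$$\mathbb P\big[\,|\widehat Z/Z(\beta,h)-1|\le\varepsilon\,\big]\ge1-\delta .$$

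Theorem 1 improves the main theorem of [1]: it replaces $\beta_{\rm 2nd}$ by $\beta_c$, removes $\zeta_n$, and includes spherical models. Unlike [3], it allows quadratic and higher-order interactions together.

Theorem 2 treats fields of constant size. To my knowledge, no polynomial-time algorithm, even a randomized one, was known throughout the open AT region. Neither theorem covers the critical boundary.

### Method and credit

We approximate the normalized partition function by its Hermite expansion of logarithmic degree. This works even when the second moment is exponentially large. We evaluate the expansion by replacing all but a few spins with Gaussians. With a field, we first recenter at a solution of the TAP equations and condition on that solution.

Several ideas are borrowed.

- Hermite expansions are used in [3], and the link between low degree and low overlap appears in [18].
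- The lower-tail argument in Lemma 4 is Talagrand's [17].
- The Gaussian replacement is Bergström's expansion [19], cut off at the scale used for branching vertices in [1]. A Gaussian resummation for dense Ising models, due to Yi, is described in [24].
- Lemma 7 is a form of quiet planting [23].
- Section 4 uses Celentano's Sudakov–Fernique method [20], and Kac–Rice conditioning on TAP solutions as in [21].

### Conventions

Constants $c,C>0$ depend only on the fixed parameters and may change between occurrences. Put $K=\lceil\Lambda_0\log(n/(\varepsilon\delta))\rceil$, where $\Lambda_0$ is a large constant chosen last. Let $\kappa>0$ be a small constant.

If $K>\kappa n$, summing over all $\sigma$ costs $e^{O(K)}$ operations. We therefore assume
$$\log n\le K\le\kappa n,\qquad\text{and put}\quad\tau=\sqrt{K/n}.$$
Decreasing $\kappa$ makes $n$ large and $\tau$ small. For a single $(\beta,h)$ it suffices to prove:

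$(*)$ There is an estimator, computable in $e^{O(K)}$ operations, whose relative error is at most $Ce^{-cK}$ with probability at least $1-Cne^{-cK}$.

## 2. General tools

**Lemma 3.** *Let $\Sigma\succ0$, and let $\Phi_0$ be a quadratic form on $\mathbb R^d$ with $\Phi_0(s)<\frac12s^T\Sigma^{-1}s$ for $s\ne0$. There is $\iota>0$ such that for each $r>0$ there are $\eta,C>0$ with the following property. If a random vector $S$ satisfies*
$$\log\mathbb Ee^{n\langle z,S\rangle}\le n\big(\tfrac12z^T\Sigma z+\iota|z|^2\big)\qquad(|z|\le r),$$
*then $\mathbb E\big[\mathbf 1_{|S|\le\eta}\,e^{n(\Phi_0(S)+\iota|S|^2)}\big]\le C$.*

*Proof.* After a linear change of coordinates, $\Sigma$ is the identity and $\Phi_0(s)\le(1-3c)|s|^2/2$ for some $c\in(0,1/3)$. For small $\iota$, Chernoff's bound in the directions of a fine finite net gives $\mathbb P(|S|>t)\le Ce^{-(1-c)nt^2/2}$ for $t\le r$. Integrate $e^{(1-2c)n|S|^2/2}$ over $|S|\le r$ using this tail bound. ∎

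### 2.1 Low-degree approximation

Let $\mathsf H(x)=\langle G,\varphi(x)\rangle$, where $G$ is a standard Gaussian vector and $\varphi$ is a polynomial map. Write $\Gamma(x,x')=\langle\varphi(x),\varphi(x')\rangle$. Define $\mathcal E_k$ by
$$e^{z\mathsf H(x)-z^2\Gamma(x,x)/2}=\sum_{k\ge0}z^k\mathcal E_k(x),$$
and put $\mathcal E=\sum_k\mathcal E_k$ and $\mathcal E_{\le K}=\sum_{k\le K}\mathcal E_k$.

Each $\mathcal E_k(x)$ is an explicit polynomial in $\mathsf H(x)$ and $\Gamma(x,x)$. The generating function gives $\mathbb E\,\mathcal E_k(x)\mathcal E_l(x')=\mathbf 1_{k=l}\Gamma(x,x')^k/k!$. So for any signed measure $\lambda$ with finite moments,
$$\mathbb E\Big(\int\mathcal E_{\le K}\,d\lambda\Big)^2=\iint\exp_K(\Gamma)\,d\lambda\,d\lambda,\qquad \exp_K(t):=\sum_{k\le K}\frac{t^k}{k!}.\tag{1}$$

Let $\pi$ be a compactly supported positive measure, and let $N$ be a set of "near" pairs $(x,x')$. Define
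$$Y=\int\mathcal E\,d\pi,\qquad Y_K=\int\mathcal E_{\le K}\,d\pi,\qquad Y_{\rm far}=\iint_{N^c}\mathcal E(x)\mathcal E(x')\,d\pi\,d\pi .$$

**Lemma 4.** *Suppose that for some $c_0,C_0>0$ and $\theta>1$:*

- *(H1) the mass of $\pi$ lies in $[1/C_0,C_0]$, and $|\Gamma|\le C_0n$ on its support;*
- *(H2) $\iint_Ne^{\theta|\Gamma|}d\pi\,d\pi\le C_0$ and $\pi^{\otimes2}(N^c)\le e^{-c_0n}$;*
- *(H3) $\mathbb E\big[Y\mathbf 1\{Y_{\rm far}>e^{-c_0n}\}\big]\le e^{-c_0n}$.*

*If $\kappa$ is small, every random variable $\widehat Y$ with $\mathbb E(\widehat Y-Y_K)^2\le4e^{-K}$ satisfies*
$$\mathbb P\big(|\widehat Y/Y-1|>e^{-cK}\big)\le Ce^{-cK}.$$
*The constants depend only on $c_0,C_0,\theta$.*

*Proof.* Let $\mathcal A=\{Y_{\rm far}\le e^{-c_0n}\}$. Since $Y^2\ge Y_{\rm far}$, (H3) gives $\mathbb P(\mathcal A^c)\le e^{-c_0n/2}$. We have
$$\mathbb E[Y^2\mathbf 1_{\mathcal A}]\le\iint_Ne^\Gamma+e^{-c_0n},\qquad \mathbb E[YY_K]=\mathbb EY_K^2=\iint\exp_K(\Gamma).$$
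Expand the square, and bound $\mathbb E[Y|Y_K|\mathbf 1_{\mathcal A^c}]$ by Cauchy–Schwarz and (H3). This gives
$$\mathbb E[(Y-Y_K)^2\mathbf 1_{\mathcal A}]\le\iint_N|e^\Gamma-\exp_K\Gamma|+e^{-c_0n}\big(1+\exp_K(C_0n)\big)+2e^{-c_0n/2}\,\mathbb E[YY_K^2]^{1/2}.$$

The first term is at most $C_0\theta^{-K}$. For $0<z<1$ we have $\exp_K(C_0n)\le z^{-K}e^{zC_0n}$. Cauchy's formula on the circle of radius $z$ gives
$$\mathbb E[\mathcal E(x)\mathcal E_k(x')^2]\le z^{-2k}e^{2z|\Gamma(x,x')|+z^2\Gamma(x',x')}\le z^{-2k}e^{3zC_0n}.$$
Choose $z$ small and then $\kappa$ small. Then $\exp_K(C_0n)$ and $\mathbb E[YY_K^2]$ are both at most $e^{c_0n/2}$. Hence
$$\mathbb E[(Y-\widehat Y)^2\mathbf 1_{\mathcal A}]\le Ce^{-cK}.\tag{2}$$

Next we bound $Y$ from below. By the Paley–Zygmund inequality, $Y\mathbf 1_{\mathcal A}\ge c$ with probability at least $c$. Also
$$|\nabla_G\log Y|^2\le Y^{-2}\Big(\iint_N|\Gamma|\,\mathcal E(x)\mathcal E(x')\,d\pi\,d\pi+C_0nY_{\rm far}\Big),$$
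and the integral has bounded expectation by (H2). So there is a set $\mathcal A'$ of probability at least $c$ on which $Y\ge c$ and $|\nabla\log Y|\le C$.

Since $\log Y$ is convex in $G$, we get $\log Y\ge-C-C\,\mathrm{dist}(G,\mathcal A')$. Gaussian concentration yields $\mathbb P(Y<e^{-t})\le Ce^{-ct^2}$ for $t\ge 0$. Take $t$ to be a small multiple of $K$, and apply Markov's inequality to (2). ∎

### 2.2 Replacing most spins by Gaussians

Let $\mu=\bigotimes_i\mu_i$, where each $\mu_i$ is a centered two-point law on $[-2,2]$ with variance at most 1. Let $\omega_i$ be the centered Gaussian law with the same variance. Define the signed measure
$$\nu_J=\sum_{B\subseteq[n],\,|B|<J}\ \bigotimes_{i\in B}(\mu_i-\omega_i)\otimes\bigotimes_{i\notin B}\omega_i .$$
The sum over all $B$ equals $\mu$.

**Lemma 5.** *Let $w_i\ge1$. Let $S(x,x')$ consist of $R$ and at most four statistics of the form $\langle u,x\rangle/n$ or $\langle u,x'\rangle/n$, with $|u_i|\le w_i$. Let $\Pi$ be a polynomial of degree at most $C_0K$ that is bounded by $e^{C_0K}$ on the complex polydisc of radius $\tau\le1/4$. Then*
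$$\Big|\iint\Pi(S)\,d(\mu-\nu_J)^{\otimes2}\Big|\le\tau^Je^{CK}\mathcal M,\qquad \mathcal M=\prod_i\big(1+C\tau^2w_i^3e^{C\tau^2w_i^2}\big),$$
*where $C$ depends only on $C_0$.*

*Proof.* Let $\Psi(z)=\iint e^{n\sum_jz_jS_j}\,d(\mu-\nu_J)^{\otimes2}$ for $|z_j|\le\tau$. The exponent is a sum $\sum_iE_i(x_i,x_i')$. Each $E_i$ has no constant term and is affine in each variable. It satisfies
$$|E_i|\le C\tau w_i(1+x_i^2+x_i'^2),\qquad |E_i|\le\tfrac14(x_i^2+x_i'^2)+C\tau^2w_i^2 .$$
Therefore the integral of $e^{E_i}$ against $\omega_i\otimes\omega_i$ has modulus at most $1+C\tau^2w_i^2e^{C\tau^2w_i^2}$.

The measure $\mu_i-\omega_i$ annihilates polynomials of degree at most two. So it annihilates $1+E_i+E_i^2/2$ in either variable. If one or both copies of $\omega_i$ are replaced by $\mu_i-\omega_i$, the integral of $e^{E_i}$ therefore has modulus at most $C\tau^3w_i^3e^{C\tau^2w_i^2}$.

Now $\Psi$ is a sum of products of these integrals, indexed by pairs $B,B'$ of size at least $J$. Multiply the modulus of each term by $\tau^{J-|B\cup B'|}\ge1$, and then sum over all pairs $B,B'$. The sum factorizes and gives $|\Psi|\le\tau^J\mathcal M$.

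By Cauchy's estimates, for each multi-index $k$,
$$\Big|\iint S^k\,d(\mu-\nu_J)^{\otimes2}\Big|\le k!\,(n\tau)^{-|k|}\tau^J\mathcal M,$$
and the coefficient of $S^k$ in $\Pi$ has modulus at most $e^{C_0K}\tau^{-|k|}$. Finally, $k!\,(n\tau^2)^{-|k|}=k!\,K^{-|k|}\le e^{CK}$, and there are at most $(C_0K+1)^5$ multi-indices. ∎

We always take
$$J=\lceil\Lambda_1K/\log(n/K)\rceil,\qquad\text{so that}\quad\tau^J\le e^{-\Lambda_1K/2},\tag{3}$$
where $\Lambda_1$ is a large constant. Since $K\ge\log n$, we have $J\log(en/J)=O(K)$. Hence $\binom{n+CJ}{CJ}=e^{O(K)}$ for each fixed integer $C$.

**Lemma 6.** *Let $f$ be a polynomial on $\mathbb R^n$ of degree $O(J)$. Let $f_1,\dots,f_4$ have degree at most two, and let $k_j=O(K)$. Then $\int f\prod_jf_j^{k_j}\,d\nu_J$ can be computed in $e^{O(K)}$ operations.*

*Proof.* The measure $\nu_J$ is an explicit signed combination of at most $\sum_{j<J}3^j\binom nj=e^{O(K)}$ product measures whose factors are point masses or centered Gaussians. After substituting the fixed coordinates and rescaling the others, it suffices to integrate against a standard Gaussian vector $g$.

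Work with power series in $z_1,\dots,z_4$ modulo $z_j^{k_j+1}$. Each ring operation costs $\mathrm{poly}(K)$. Write $\sum_jz_jf_j(g)=\frac12g^TTg+l^Tg+l_0$, and put $\Sigma=(\mathrm{Id}-T)^{-1}$. The moments $\mathsf m_a=\mathbb E[g^ae^{\sum_jz_jf_j(g)}]$ satisfy
$$\mathsf m_0=\exp\Big(l_0+\tfrac12l^T\Sigma l+\sum_{k\ge1}\frac{\operatorname{tr}T^k}{2k}\Big),\qquad \mathsf m_{a+e_i}=(\Sigma l)_i\,\mathsf m_a+\sum_j\Sigma_{ij}a_j\,\mathsf m_{a-e_j}.$$
The recursion is Gaussian integration by parts. All series terminate after $O(K)$ terms.

There are $e^{O(K)}$ multi-indices with $|a|\le\deg f$. Compute all these moments and extract the coefficient of $\prod_jz_j^{k_j}/k_j!$. ∎

## 3. Proof of Theorem 1

Replacing $G$ by $-G$ handles negative $\beta$, so let $0\le\beta\le\beta_*$. All constants below are uniform in this range. Let $\mu=\pi$ be uniform on $\{\pm1\}^n$ and let $\mathsf H=\beta H$. Then $Y=Y_\beta:=Z(\beta,0)/\mathbb EZ(\beta,0)$, and (H1) holds.

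By the definition of $\beta_c$, we can fix $\beta_1>\beta_*$ with $\mathbb E\log Y_{\beta_1}=o(n)$.

### 3.1 Planting

Let $\Theta$ be the array with $\langle G,\Theta\rangle=H(1,\dots,1)$. Adding $\beta\Theta$ to $G$ adds $n\beta\xi(\bar x)$ to $H(x)$, where $\bar x=\frac1n\sum_i x_i$.

Call a function of $G$ *invariant* if it is unchanged by the maps $G_{i_1\dots i_p}\mapsto\sigma_{i_1}\cdots\sigma_{i_p}G_{i_1\dots i_p}$, for $\sigma\in\{\pm1\}^n$. For invariant $f$, the Gaussian shift formula gives
$$\mathbb E[Y_\beta f(G)]=\mathbb Ef(G+\beta\Theta).\tag{4}$$

**Lemma 7.** *Let $T$ be invariant and $C\sqrt n$-Lipschitz, with $\mathbb P(T\le0)\ge1/2$. For each $s>0$ and all large $n$, we have $\mathbb P(T(G+\beta_1\Theta)>sn)\le e^{-c(s)n}$.*

*Proof.* By Gaussian concentration, $Y_{\beta_1}\ge e^{-o(n)}$ with probability $1-o(1)$. By (4) at $\beta_1$, it follows that $\mathbb P(T(G+\beta_1\Theta)\le0)\ge e^{-o(n)}$. Concentration then forces $\mathbb ET(G+\beta_1\Theta)\le o(n)$. A further application of concentration proves the claim. ∎

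**Verification of (H2).** Let $W_{ij}=(G_{ij}+G_{ji})/\sqrt{2n}$. This is a GOE matrix, and $\|W\|\to2$ in probability. The shift by $\beta_1\Theta$ adds to $W$ a rank-one matrix of norm $\vartheta=\beta_1\sqrt{\xi''(0)}$.

If $\vartheta>1$, the norm of the shifted matrix tends to $\vartheta+1/\vartheta>2$ [16]. This contradicts Lemma 7 for $T=n(\|W\|-2-s)$ with small $s$. Hence $\vartheta\le1$, and so $\beta_*^2\xi''(0)<1$.

Choose $\eta\in(0,1)$ and $\theta>1$ such that $\theta\beta_*^2\xi(t)\le(1-c)t^2/2$ on $[0,\eta]$. Set $N=\{|R|\le\eta\}$. The bound $\mu^{\otimes2}(|R|>t)\le2e^{-nt^2/2}$ gives (H2).

**Verification of (H3).** Apply Lemma 7 to $T=\log(Y_\beta/2)$. Note that we plant at $\beta_1$ but evaluate at $\beta$. The processes $H(x)$ and $H(-x)$ have the same law. So for each $s>0$, with probability at least $1-2e^{-c(s)n}$,
$$\int\mathcal E(x)\,e^{n\beta\beta_1\xi(|\bar x|)}\,d\mu\le4e^{sn}.\tag{5}$$

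Let $X=\int_{|\bar x|>\eta}\mathcal E(x)e^{n\beta^2\xi(\bar x)}d\mu$. We claim that for some $c_1>0$,
$$\mathbb P(X>e^{-c_1n})\le e^{-c_1n}.\tag{6}$$
If $\beta^2\xi(1)\le\eta^2/4$, then $\mathbb EX\le2e^{-n\eta^2/4}$ and Markov's inequality applies. Otherwise $\beta(\beta_1-\beta)\xi(\eta)$ is bounded below. Since $X$ is at most $e^{-n\beta(\beta_1-\beta)\xi(\eta)}$ times the left side of (5), a small $s$ gives (6).

Call $x'$ *bad* if $\int_{|R(x,x')|>\eta}\mathcal E(x)\,d\mu(x)>e^{-c_1n}$. Put $Y_{\rm bad}=\int_{\rm bad}\mathcal E\,d\mu$. Then
$$Y_{\rm far}\le e^{-c_1n}Y+Y\,Y_{\rm bad}.$$
The shift formula and symmetry give $\mathbb EY_{\rm bad}=\mathbb P(X>e^{-c_1n})\le e^{-c_1n}$.

Now work under the probability measure $Y\,d\mathbb P$. The mean of $Y_{\rm bad}/Y$ is at most $e^{-c_1n}$. So $Y_{\rm bad}\le e^{-c_1n/2}Y$ except with probability $e^{-c_1n/2}$. By (4) and (5), $Y\le4e^{c_1n/8}$ except with exponentially small probability. When both bounds hold, $Y_{\rm far}\le20e^{-c_1n/4}$. This proves (H3).

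### 3.2 The estimator

Split $H=H_2+H_>$ into its quadratic part and the rest. These parts are independent. Let $\Gamma_2,\mathcal E^{(2)}_j$ and $\Gamma_>,\mathcal E^>_l$ be the objects of Section 2.1 for $\beta H_2$ and $\beta H_>$. Then $\mathcal E_k=\sum_{j+l=k}\mathcal E^{(2)}_j\mathcal E^>_l$. Define
$$\widehat Y=\sum_{j+l\le K,\ l<J}\int\mathcal E^{(2)}_j\mathcal E^>_l\,d\nu_J ,$$
and let $Y'$ be the same expression with $\mu$ in place of $\nu_J$.

The integrand is a combination of $\mathrm{poly}(K)$ terms $H_>^lH_2^j|x|^{2k}$, with $l<J$ and $j,k=O(K)$. The polynomial $H_>^l$ has degree $O(J)$, so it can be expanded in $e^{O(K)}$ operations. Lemma 6 then computes $\widehat Y$ in $e^{O(K)}$ operations.

For $|R|\le1$ we have $|\Gamma_2|\le Cn|R|^2$ and $|\Gamma_>|\le Cn|R|^3$. Also $\iint|R|^kd\mu^{\otimes2}\le(k/n)^{k/2}\le(\sqrt3\,\tau)^k$ for $k\le3K$. By orthogonality,
$$\mathbb E(Y_K-Y')^2=\sum_{j+l\le K,\ l\ge J}\iint\frac{\Gamma_2^j\Gamma_>^l}{j!\,l!}\,d\mu^{\otimes2}\le\sum_{j\ge0,\ l\ge J}\frac{(CK)^j(CK\tau)^l}{j!\,l!}\le\tau^Je^{CK}.$$
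Similarly, $\mathbb E(Y'-\widehat Y)^2=\iint\Pi(R)\,d(\mu-\nu_J)^{\otimes2}$, where $\Pi=\sum_{j+l\le K,\,l<J}\Gamma_2^j\Gamma_>^l/(j!\,l!)$. Lemma 5 with $w_i=1$ bounds this by $\tau^Je^{CK}$.

By (3), a large $\Lambda_1$ makes both errors at most $e^{-K}$. Lemma 4 now proves $(*)$ for $\widehat Z=e^{n\beta^2\xi(1)/2}\widehat Y$.

**Uniformity in $\beta$.** By Markov's inequality for the sum of the absolute entries of $G$, we have $\max_\sigma|H(\sigma)|\le n^C/\delta$ with probability at least $1-\delta/2$. On this event $\log Z(\cdot,0)$ is $n^C/\delta$-Lipschitz.

Round $\beta$ toward zero to a grid of mesh $\varepsilon\delta n^{-C}/10$, and output the estimate at the grid point. The grid has $\mathrm{poly}(n/(\varepsilon\delta))$ points. For large $\Lambda_0$, a union bound proves the Ising case.

**The spherical case.** Let $\mu$ be uniform on the sphere, and replace sign changes by orthogonal maps. The tail and moment bounds for $R$ still hold. So Section 3.1 and the bound on $Y_K-Y'$ are unchanged.

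Here we can take $\widehat Y=Y'$. Indeed, the spherical mean of a homogeneous polynomial is an explicit multiple of its Gaussian mean. Split $H_>^l$ into homogeneous parts and use the proof of Lemma 6.

It remains to treat $K>\kappa n$. The standard bound $\mathbb E\max|H|\le Cn$ and concentration give $\max|H|\le CK$ with probability at least $1-e^{-K}$. On this event, a Taylor polynomial of $e^{\beta H}$ of degree $O(K)$ has pointwise relative error at most $e^{-K}$. It has at most $2^{n+O(K)}=e^{O(K)}$ monomials, and we integrate them one at a time. ∎

## 4. Proof of Theorem 2

### 4.1 Notation and cited results

Now $H(\sigma)=\frac12\sigma^TW\sigma$, with $W$ as in Section 3.1. Write $Z=Z(\beta,h)$. Let $\mathbb G$ be the Gibbs measure and $m^{\mathbb G}$ its mean. Put
$$V\sim N(0,\beta^2q),\qquad M=\tanh(h+V),\qquad\Delta=1-M^2,\qquad b_*=\beta^2(1-q).$$
Let $A=\mathbb E[\Delta\,(M,V)^T(M,V)]$, a positive definite $2\times2$ matrix. Let $\ell=\alpha-2\beta^2A_{11}$, so that $\ell<1$. Gaussian integration by parts gives
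$$\mathbb EVM=qb_*,\qquad A_{12}=q\ell,\qquad A_{22}=qb_*-2\beta^2q^2\ell.\tag{7}$$

For $v\in\mathbb R^n$ define
$$m=\tanh(h+v),\quad d_i=1-m_i^2,\quad D=\operatorname{diag}(d_i),$$
$$Q=|m|^2/n,\quad b=\beta^2(1-Q),\quad u=\langle v,m\rangle/n.$$
Let $S_\rho$ be the set of $v$ whose empirical law is within $\rho$ of the law of $V$ in 2-Wasserstein distance. As $\rho\to0$, empirical averages of continuous functions of at most quadratic growth converge to their Gaussian values, uniformly on $S_\rho$.

The TAP free energy and its derivatives in $m$ are
$$F(m)=\tfrac\beta2m^TWm+h\sum_im_i-\sum_iI(m_i)+\tfrac{n\beta^2}4(1-Q)^2,$$
$$\nabla F=\beta Wm-v-bm,\qquad\nabla^2F=\beta W-D^{-1}-b\,\mathrm{Id}+\tfrac{2\beta^2}nmm^T.$$
Call $v$ a *TAP solution* if $\beta Wm=v+bm$. Call it *regular* if in addition $\nabla^2F(m)$ is nonsingular.

Bolthausen's iteration is
$$m^0=0,\qquad m^1=\sqrt q\,\mathbf 1,\qquad v^k=\beta Wm^k-b_*m^{k-1},\qquad m^{k+1}=\tanh(h+v^k).$$
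We use three known results, valid when $\alpha<1$.

**(K1) State evolution [13, 14].** For fixed $t$, empirical averages of pseudo-Lipschitz functions of $(v_i^1,\dots,v_i^t)$, of any order, converge in probability to expectations over a nondegenerate centered Gaussian vector $(V_1,\dots,V_t)$. Its covariance is $\mathbb EV_jV_k=\beta^2\mathbb EM_jM_k$, where $M_0=0$, $M_1=\sqrt q$ and $M_{k+1}=\tanh(h+V_k)$. Each $V_k$ has the law of $V$, and $\mathbb E(M_{t+1}-M_t)^2\to0$ as $t\to\infty$.

**(K2) Kusuoka–Nakajima [12, Theorem 1.1 and the overlap tail bound in §1.3].** We have
$$\tfrac1n\mathbb E\log Z\to\mathbb E\log\cosh(h+V)+\beta^2(1-q)^2/4.$$
For each $\eta>0$ there are $c,C>0$ with $\mathbb E\,\mathbb G^{\otimes2}(|\langle\sigma,\sigma'\rangle/n-q|\ge\eta)\le Ce^{-cn}$. The constants are uniform on compact subsets of $\{\beta,h>0,\ \alpha<1\}$.

**(K3) Chen–Tang [15, Theorem 3].** If the overlap converges to $q$ in $L^2$, locally uniformly in $\beta$, then
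$$\lim_{t\to\infty}\limsup_{n\to\infty}\tfrac1n\mathbb E|m^{\mathbb G}-m^t|^2=0.$$

The hypothesis of (K3) follows from (K2). Some of these sources omit the diagonal of $W$, or use $\beta^2(1-|m^k|^2/n)$ in place of $b_*$. By induction, this changes each fixed iterate by $o(\sqrt n)$ in probability.

### 4.2 Finding a TAP solution

**Proposition 8.** *For every $\eta>0$ there is $c_\eta>0$ such that the following holds for every $\rho>0$ and all large $n$. With probability at least $1-e^{-c(\eta,\rho)n}$, we have $\|W\|\le3$, and there is a regular TAP solution $v\in S_\rho$ such that:*

1. *a deterministic algorithm computes $v$ to within $e^{-n^2}$ in $\mathrm{poly}(n)$ operations;*
2. *$|\log Z-F(m)|\le\rho n$;*
3. *$\mathbb G(|\langle\sigma-m,z\rangle|>\eta\sqrt n)\le e^{-c_\eta n}$ for every unit vector $z$.*

*Proof.* Write $o_t(1)$ for deterministic quantities that vanish as $t\to\infty$. Write $o(1)$ for quantities that vanish in probability as $n\to\infty$ with $t$ fixed.

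**Step 1: local concavity.** We show that there are $r,c_*>0$ such that, for each large $t$, with probability tending to one,
$$\nabla^2F(m)\preceq-c_*\mathrm{Id}\quad\text{for all }m\in(-1,1)^n\text{ with }|m-m^{t+1}|\le r\sqrt n.\tag{8}$$

Write a unit vector as $x=n^{-1/2}\sum_{k=1}^tz_km^k+x_\perp$, with $x_\perp$ orthogonal to $m^1,\dots,m^t$. Put $a=\langle m^t,x\rangle/\sqrt n$. By nondegeneracy in (K1), the $z_k$ are bounded for fixed $t$, with probability tending to one. So the errors below are uniform in $x$.

Substituting $\beta Wm^k=v^k+b_*m^{k-1}$ gives
$$\beta x^TWx=\frac2{\sqrt n}\Big\langle x,\sum_kz_kv^k\Big\rangle+\beta x_\perp^TWx_\perp+\sum_{j,k}z_jz_k\frac{b_*\langle m^j,m^{k-1}\rangle-\langle m^j,v^k\rangle}n .$$
Integration by parts gives $\mathbb EM_jV_k=b_*\mathbb EM_{j-1}M_k$. Thus the coefficients in the last sum tend to an antisymmetric matrix, and that sum is $o(1)$.

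The iterates arise from adaptively chosen linear observations $Wm^1,\dots,Wm^t$. Given these, the restriction of $W$ to the orthogonal complement of $m^1,\dots,m^t$ has its unconditioned law.

Let $g$ be an independent standard Gaussian vector. The process $x_\perp^TWx_\perp$ has smaller $L^2$ increments than $2|x_\perp|\langle g,x_\perp\rangle/\sqrt n$, because
$$\|yy^T-y'y'^T\|_F^2\le2\big|\,|y|y-|y'|y'\big|^2.$$
Also $\langle g,x-x_\perp\rangle/\sqrt n=o(1)$. Apply the Sudakov–Fernique inequality conditionally, and then Gaussian concentration to both suprema. With $\zeta=\sum_kz_kv^k+\beta|x_\perp|g$, we obtain
$$\sup_{x,m}x^T\nabla^2F(m)x\le\sup_{x,m}\Big\{\frac{2\langle x,\zeta\rangle}{\sqrt n}-x^TD^{-1}x-b_*+2\beta^2a^2\Big\}+Cr+o_t(1)+o(1).$$

For $0<\lambda\le1/2$, the expression in braces equals
$$\frac{2\langle x,\zeta+2\beta^2am^t\rangle}{\sqrt n}-x^T(D^{-1}-\lambda)x-\lambda-b_*-2\beta^2a^2 .$$
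Completing the square bounds it by
$$\frac1n\sum_i\frac{d_i}{1-\lambda d_i}\,(\zeta_i+2\beta^2am_i^t)^2-\lambda-b_*-2\beta^2a^2.\tag{9}$$

By (K1), the pair $(v_i^t,\zeta_i)$ is empirically asymptotic to $(V,\ aV/q+\Xi)$. Here $\Xi$ is an independent centered Gaussian of variance $\beta^2(1-a^2/q)$. In particular, the limiting fourth moment of $\zeta_i$ is $3\beta^4$ for every $t$.

By Cauchy–Schwarz, replacing both $m$ and $m^t$ by $m^{t+1}$ in (9) therefore costs $Cr+o_t(1)+o(1)$, with $C$ independent of $t$. Up to this error, (9) equals
$$a^2\Big[\frac{A_{22}}{q^2}+\frac{4\beta^2A_{12}}q+4\beta^4A_{11}-\frac{b_*}q-2\beta^2+O(\lambda)\Big]-\lambda(1-\alpha)+O(\lambda^2).$$
By (7), the bracket is $-2\beta^2(1-\alpha)+O(\lambda)$. Choosing $\lambda$ small, then $r$ small, then $t$ large proves (8).

**Step 2: concentration of the Gibbs measure.** Put $\eta_1=\eta^2/200$. By (K2), there is $c'=c'(\eta)>0$ such that, with probability tending to one,
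$$\mathbb G^{\otimes2}(|\langle\sigma,\sigma'\rangle/n-q|>\eta_1)\le e^{-3c'n}.$$
On this event, any two sets of Gibbs mass at least $e^{-c'n}$ have barycenters whose inner product is within $2\eta_1n$ of $qn$. So every such barycenter is within $\sqrt{8\eta_1n}=\eta\sqrt n/5$ of $m^{\mathbb G}$.

It follows that each half-space $\{\langle\sigma-m^{\mathbb G},z\rangle>\eta\sqrt n/4\}$, with $|z|=1$, has mass less than $e^{-c'n}$. By (K3), for large $t$ and $n$, with probability at least $0.9$,
$$\mathbb G\big(|\langle\sigma-m^{t+1},z\rangle|>\eta\sqrt n/2\big)\le2e^{-c'n}\quad\text{for all unit }z.\tag{10}$$

**Step 3: boosting the probability.** By (K1), (K2) and concentration of $\log Z$, with probability tending to one,
$$\|W\|\le2.5,\quad v^t\in S_{o_t(1)},\quad|\nabla F(m^{t+1})|\le o_t(1)\sqrt n,\quad|\log Z-F(m^{t+1})|\le o_t(1)n.\tag{11}$$
For the last bound, use (7) and the identity
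$$\frac{F(m)}n=\frac1n\sum_i\log\cosh(h+v_i)+\frac{\beta^2(1-Q)^2}4+\frac{bQ-u}2+\frac{\langle m,\nabla F\rangle}{2n}.$$

Fix a large $t$. The set of matrices satisfying (8), (10) and (11) has probability at least $1/2$. For any fixed $s>0$, Gaussian concentration puts $W$ within Frobenius distance $s$ of this set, except with probability $e^{-c(s)n}$.

Such a perturbation moves the iterates and the gradient in (11) by at most $C_ts\sqrt n$. It moves the Hessian at each point by at most $\beta s$. It moves all energies, and $F(m^{t+1})$, by at most $C_tsn$.

Take $s$ small. Then, with probability at least $1-e^{-cn}$:

- (8) holds with $r/2$ and $c_*/2$;
- (10) holds with threshold $3\eta\sqrt n/4$ and bound $e^{-c'n/2}$;
- (11) holds with $\|W\|\le3$.

**Step 4: the exact solution.** Let $m$ maximize $F$ on the convex body
$$\{m\in[-1,1]^n:|m-m^{t+1}|\le r\sqrt n/2\}.$$
Strong concavity and (11) give $|m-m^{t+1}|\le o_t(1)\sqrt n$. Since $I'(\pm1)=\pm\infty$, the maximizer is not on a face of the cube. So it is an interior critical point, and $v=\beta Wm-bm$ is a regular TAP solution.

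Comparing with the definition of $v^t$ gives $|v-v^t|\le o_t(1)\sqrt n$. For large $t$ we obtain $v\in S_\rho$ and claims 2 and 3, with $c_\eta=c'/2$.

The body contains a ball of constant radius, and $F$ is concave on it with oscillation $O(n)$. The ellipsoid method therefore maximizes $F$ to within $e^{-3n^2}$ in $\mathrm{poly}(n)$ operations. Strong concavity and the formula $v=\beta Wm-bm$ give claim 1. ∎

### 4.3 Conditioning on the solution

Let $\mathbb P_v$ be the law of $W$ conditioned on the linear constraint $\beta Wm=v+bm$. Under $\mathbb P_v$, the restriction of $W$ to $m^\perp$ has its unconditioned law. Let $\mathbf E$ denote expectation over a vector $v$ of independent copies of $V$.

**Proposition 9.** *For small $\rho$ and any jointly Borel family of events $\mathcal B_v$,*
$$\mathbb P\big(\|W\|\le3,\text{ and }W\in\mathcal B_v\text{ for some regular TAP solution }v\in S_\rho\big)\le Cn\,\big(\mathbf E[\mathbf 1_{S_\rho}\mathbb P_v(\mathcal B_v)]\big)^c.$$

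*Proof.* Apply the Kac–Rice formula [22, Chapter 6] to the map $v\mapsto\beta Wm-v-bm$. The formula is an identity of measures in $(v,W)$, so it applies to Borel events. It bounds the probability by
$$\int_{S_\rho}p(v)\,\mathbb E_v\big[|\det\mathsf J|\,\mathbf 1_{\|W\|\le3}\mathbf 1_{\mathcal B_v}\big]\,dv,\qquad\mathsf J=-D^{1/2}\,\nabla^2F\,D^{1/2}.\tag{12}$$
Here $p(v)$ is the density of $\beta Wm\sim N(0,\beta^2(Q\,\mathrm{Id}+mm^T/n))$ at $v+bm$. Explicitly,
$$p(v)=\frac{(2\pi\beta^2Q)^{-n/2}}{\sqrt2}\exp\Big(-\frac{|v|^2}{2\beta^2Q}-\frac{nb^2}{2\beta^2}+\frac{n(u-bQ)^2}{4\beta^2Q^2}\Big).$$

**The determinant.** Couple $W\sim\mathbb P_v$ with an unconditioned GOE matrix $W'$ having the same restriction to $m^\perp$. Put $\mathsf K=\beta D^{1/2}W'D^{1/2}$.

The quadratic forms $\mathsf J$ and $\mathrm{Id}+bD-\mathsf K$ agree on a hyperplane, so their difference has rank at most two. When $\|W\|\le3$ we have $\|\mathsf J\|\le C$, and interlacing of singular values gives
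$$|\det\mathsf J|\le Cn\,|\mathsf D|,\qquad\mathsf D=\det\big((1+\mathrm in^{-1/2})\mathrm{Id}+bD-\mathsf K\big).$$
We claim that
$$\mathbb E|\mathsf D|^2\le Ce^{nb^2/\beta^2}.\tag{13}$$

Expand $\mathsf D$ over permutations. Split each diagonal entry, and each factor $\mathsf K_{ij}^2$ from a transposition, into its mean and its centered part. Combine the two orientations of each longer cycle. The resulting random monomials are orthogonal.

The second moments of the monomials with vertex set $T$ sum to
$$\sum_{\varsigma\in\mathrm{Sym}(T)}2^{\mathrm{cycles}(\varsigma)}\prod_{j\in T}\frac{\beta^2d_j^2}n=(|T|+1)!\prod_{j\in T}\frac{\beta^2d_j^2}n .$$
Their common coefficient is a sum over partial matchings of $T^c$. For $g\sim N(0,1)$, it equals
$$\mathbb E_g\prod_{j\notin T}\big(1+bd_j+\mathrm i(1+\beta d_jg)/\sqrt n\big).$$
Shift the contour by $g\mapsto g+\mathrm ib\sqrt n/\beta$. This cancels each $bd_j$ and multiplies the modulus of the Gaussian density by $e^{nb^2/(2\beta^2)}$.

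For small $\rho$, the number $\alpha_v=\frac{\beta^2}n\sum_jd_j^2$ is at most $(1+\alpha)/2<1$. Since $|1+\mathrm iy|\le e^{y^2/2}$, the coefficient has modulus at most
$$e^{nb^2/(2\beta^2)}\,\mathbb Ee^{(1+2\beta|g|+\alpha_vg^2)/2}\le Ce^{nb^2/(2\beta^2)}.$$
The second moments, summed over all $T$, total at most $\sum_k(k+1)\alpha_v^k\le C$. This proves (13).

**The integral over $v$.** Put
$$\varpi=\beta(1-q),\qquad s=\Big(\frac{|v|^2}{n\beta^2q}-1,\ \frac Qq-1,\ \frac{u-bq}{\beta q}\Big).$$
By (13) and Cauchy–Schwarz, (12) is at most $Cn\,\mathbf E[\mathbf 1_{S_\rho}e^{n\Phi}\mathbb P_v(\mathcal B_v)^{1/2}]$, where
$$\Phi=-\tfrac12\log(1+s_2)+\frac{(1+s_1)s_2}{2(1+s_2)}+\frac{(u-bQ)^2}{4\beta^2Q^2}=\Phi_0(s)+O(|s|^3),$$
$$\Phi_0(s)=\tfrac14\big[s_1^2-(s_1-s_2)^2+(s_3-\varpi s_2)^2\big].$$

Let $g=V/(\beta\sqrt q)$ and $f(g)=M/\sqrt q$, so that $f'=\beta\Delta$. Under $\mathbf E$, the vector $s$ is an average of independent copies of
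$$X=(g^2-1,\ f^2-1,\ gf-f').$$
This vector is centered and has a finite moment generating function near zero. Its coordinates have different growth rates in $g$, so its covariance $\Sigma$ is nonsingular. Integration by parts gives
$$\mathbb EX_1^2=2,\qquad\mathbb EX_1X_2=2\ell,\qquad\mathbb EX_1X_3=2\varpi,\qquad\mathbb EX_3^2=1+\alpha.$$

We check the hypothesis of Lemma 3 on $\Phi_0$. Given $s\in\mathbb R^3$, let $\psi=s^T\Sigma^{-1}X$. Then $s=\mathbb E[\psi X]$ and $s^T\Sigma^{-1}s=\mathbb E\psi^2$. Write $\psi=\frac12s_1X_1+\psi_0$, where $\psi_0$ is orthogonal to $X_1$.

The variable $X_0=X_3-\varpi X_1$ is also orthogonal to $X_1$, and $\mathbb EX_0^2=1+\alpha-2\varpi^2$. By Cauchy–Schwarz,
$$(s_3-\varpi s_2)^2=\big(\varpi(s_1-s_2)+\mathbb E\psi_0X_0\big)^2\le\tfrac{1+\alpha}2\big((s_1-s_2)^2+2\mathbb E\psi_0^2\big).$$
Therefore
$$\tfrac12s^T\Sigma^{-1}s-\Phi_0(s)\ge\tfrac{1-\alpha}8\big((s_1-s_2)^2+2\mathbb E\psi_0^2\big).$$
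If the right side vanishes, then $\psi_0=0$ and $s_1=s_2=\ell s_1$. Since $\ell<1$, this forces $s=0$.

On $S_\rho$ the vector $s$ is small. So Lemma 3 gives $\mathbf E[\mathbf 1_{S_\rho}e^{\theta n\Phi}]\le C$ for some $\theta\in(1,2]$. Hölder's inequality completes the proof. ∎

### 4.4 The conditioned model

Fix $v\in S_\rho$ and work under $\mathbb P_v$. Let $\mu$ be the law of $x=\sigma-m$, where the $\sigma_i\in\{\pm1\}$ are independent with means $m_i$. For $x\in\mathbb R^n$ put
$$a=(a_1,a_2)=\tfrac1n\big(\langle m,x\rangle,\langle v,x\rangle\big),\qquad x^\perp=x-\frac{a_1}Qm,\qquad\mathsf H(x)=\tfrac\beta2(x^\perp)^TWx^\perp .$$
This is a centered Gaussian field as in Section 2.1. Its covariance is
$$\Gamma(x,x')=\tfrac{n\beta^2}2\,(R-a_1a_1'/Q)^2.$$

On the support of $\mu$ we have $|x^\perp|^2=n(1-Q-2a_1-a_1^2/Q)$. The TAP equation gives $\langle\beta Wm-v,x\rangle=nba_1$ and
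$$\tfrac\beta2x^TWx=\mathsf H(x)+n\Big[\frac{a_1a_2}Q+\frac{(bQ-u)a_1^2}{2Q^2}\Big].$$
Substituting $\sigma=m+x$ and using these three identities yields, for every $\sigma$,
$$2^{-n}e^{\beta H(\sigma)+h\sum_i\sigma_i}=e^{F(m)}\,\mu(\{x\})\,e^{U(x)}\,\mathcal E(x),\tag{14}$$
where
$$U=n\Big[\frac{a_1a_2}Q-\frac{ua_1^2}{2Q^2}+\beta^2\Big(a_1+\frac{a_1^2}{2Q}\Big)^2\Big].$$

**Verification of (H1) and (H2).** As $\rho\to0$, the quadratic part of $U/n$ tends to $\frac12a^TBa$, where
$$B=\begin{pmatrix}2\beta^2-b_*/q&1/q\\1/q&0\end{pmatrix}.$$
By (7),
$$\det(\mathrm{Id}-AB)=(1-\ell)(1-\ell-2\beta^2A_{11})=(1-\ell)(1-\alpha)>0.$$
Since $\det B<0$, the matrix $A^{1/2}BA^{1/2}$ has one negative eigenvalue. Its other eigenvalue must then be less than 1. Thus $B\prec A^{-1}$.

Put $w_i=1+|v_i|$. Under $\mu^{\otimes2}$, the vector $(a,a',R)$ is an average of independent centered vectors $X^{(i)}$ with $|X^{(i)}|\le Cw_i$. As $\rho\to0$, their average covariance tends to $A\oplus A\oplus(\alpha/\beta^2)$. Taylor expansion and Hoeffding's lemma give
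$$\log\mathbb Ee^{\langle z,X^{(i)}\rangle}\le\tfrac12\operatorname{Var}\langle z,X^{(i)}\rangle+C|z|^2w_i^2\min(1,|z|w_i).$$
The average of $w_i^2\min(1,rw_i)$ is arbitrarily small when $r$ and $\rho$ are small.

Since $B\prec A^{-1}$ and $\alpha<1$, Lemma 3 applies to the form $\frac12(a^TBa+a'^TBa'+\beta^2R^2)$. It also applies to $\frac12a^TBa$ alone. We obtain $\eta_0,\rho_0>0$ and $\theta>1$ such that the following holds uniformly in $v\in S_{\rho_0}$. With $\Omega=\{|a|\le\eta_0\}$ and $N=\{|R|\le\eta_0\}$,
$$\int_\Omega e^{\theta U}d\mu\le C,\qquad\iint_{\Omega^2\cap N}e^{U(x)+U(x')+\theta\Gamma}\,d\mu^{\otimes2}\le C.\tag{15}$$

By Hoeffding's inequality, $a_1$, $a_2$ and $R$ are subgaussian with variance proxy $C/n$. On the support of $\mu$ they are bounded, $|U|\le Cn|a|^2$, and $\Gamma\le Cn(R^2+a_1^2)$. Hence, for some $c_3>0$,
$$\int e^{c_3|U|}d\mu\le C,\qquad\iint e^{c_3\Gamma}d\mu^{\otimes2}\le C,\qquad\mu(\Omega^c)+\mu^{\otimes2}(N^c)\le e^{-cn}.\tag{16}$$

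Set $\pi=\mathbf 1_\Omega e^U\mu$. Its mass is bounded below, because $|a|\le C/\sqrt n$ with $\mu$-probability at least $1/2$. The rest of (H1) and (H2) follows from (15), (16) and Hölder's inequality. Define $Y$, $Y_K$ and $Y_{\rm far}$ from this $\pi$ and $N$.

**Verification of (H3).** We use Proposition 8 with $\eta=\eta_0/C$, for a large constant $C$. Put $c_1=c_\eta/4$, and take $\rho\le c_1/2$.

Suppose $v$ is the solution supplied by that proposition. Apply claim 3 in the directions $m$, $v$ and $x'$. This gives $\mathbb G(\Omega^c)\le2e^{-c_\eta n}$ and $\mathbb G^{\otimes2}(N^c)\le e^{-c_\eta n}$. By (14),
$$|e^{F(m)}Y/Z-1|\le2e^{-c_\eta n}.\tag{17}$$
By claim 2, $W$ also belongs to the event
$$\mathcal G_v=\{Y\ge e^{-2\rho n},\ Y_{\rm far}\le e^{-3c_1n}\}.$$

**Lemma 10.** *For small enough $\rho$, every $v\in S_\rho$ with $\mathbb P_v(\mathcal G_v)\ge e^{-\rho n}$ satisfies (H3), with a constant independent of $v$.*

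*Proof.* We may assume $\pi^{\otimes2}(N^c)>0$. Represent $\mathsf H(x)=\langle G,\varphi(x)\rangle$, and let $T(G,x)=\log Y_{\rm far}(G+\varphi(x))$. This function is $C\sqrt n$-Lipschitz in $G$.

The shift adds $\beta^2\langle x,y^\perp\rangle^2/(2n)$ to $\mathsf H(y)$. For $y$ in the support of $\mu$, the coordinates of $y^\perp$ are bounded. So flipping one spin of $x$ changes $T$ by at most $C$.

Let $\bar T$ be the mean of $T$ under $\mathbb P\otimes\mu$. By Gaussian concentration and the bounded-differences inequality, the event $|T-\bar T|\ge c_1n$ has exponentially small $\mathbb P\otimes\mu$-measure. By (15) and Hölder's inequality,
$$(\mathbb P\otimes\pi)\big(|T-\bar T|\ge c_1n\big)\le e^{-c_2n},$$
where $c_2>0$ does not depend on $\rho$. Take $\rho<c_2/3$.

The Gaussian shift formula gives $\mathbb E_v[Yf(\log Y_{\rm far})]=\int\mathbb Ef(T)\,d\pi$ for bounded $f$. Hence
$$(\mathbb P\otimes\pi)(T\le-3c_1n)\ge\mathbb E_v[Y\mathbf 1_{\mathcal G_v}]\ge e^{-3\rho n}>e^{-c_2n}.$$
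It follows that $\bar T\le-2c_1n$. Therefore $\mathbb E_v[Y\mathbf 1\{Y_{\rm far}>e^{-c_1n}\}]\le e^{-c_2n}$, which gives (H3) with $c_0\le\min(c_1,c_2)$. ∎

Fix $\rho$ small enough for this section and for Proposition 9.

### 4.5 The estimator

We first replace $\mathbf 1_\Omega e^U$ by a polynomial in $U$. For small $\lambda>0$ define
$$\chi(z)=\frac{\lambda z}{1-(1-\lambda)z},\qquad e^{t\chi(z)}=\sum_kp_k(t)z^k,\qquad\mathsf p=\sum_{k\le\Lambda_2K}p_k,$$
where $\Lambda_2$ is a large integer. Then $\deg p_k\le k$. Since $\chi(1)=1$, we have $\sum_kp_k(t)=e^t$. On the closed unit disc, $|\chi|\le1$ and $\operatorname{Re}\chi\ge-\lambda$. In particular, $|p_k(t)|\le e^{|t|}$ for complex $t$.

Put $s=\sqrt\theta$. Choose $\lambda$ small, and then $r_1>1$ close to 1, so that $s\operatorname{Re}\chi\in[-c_3,\theta]$ on $|z|\le r_1$. By (15), (16) and Cauchy's formula,
$$\|\mathbf 1_\Omega\,p_k(U)\|_{L^s(\mu)}\le Cr_1^{-k}.$$
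Cauchy's formula on a small circle, together with (16), gives $\|p_k(U)\|_{L^{2s}(\mu)}\le C^{k+1}$. Hence $\|\mathbf 1_{\Omega^c}\mathsf p(U)\|_{L^s(\mu)}\le e^{C\Lambda_2K-cn}$. For $\kappa$ small in terms of $\Lambda_2$, we conclude that
$$\|\mathbf 1_\Omega e^U-\mathsf p(U)\|_{L^s(\mu)}\le Ce^{-c\Lambda_2K},\tag{18}$$
with $c$ and $C$ independent of $\Lambda_2$.

Define
$$\widehat Y=\int\mathsf p(U)\,\mathcal E_{\le K}\,d\nu_J,\qquad\widehat Z=e^{F(m)}\widehat Y.$$
The integrand is an explicit polynomial of degree $O(K)$ in $\mathsf H(x)$, $|x|^2$, $a_1$ and $a_2$. Given $v$ and $W$, Lemma 6 computes $\widehat Y$ in $e^{O(K)}$ operations.

**Mean-square error.** Let $Y'=\int\mathsf p(U)\mathcal E_{\le K}\,d\mu$, and let $s'$ be the exponent conjugate to $s$. For $0<z<1$ we have $\exp_K\Gamma\le z^{-K}e^{z\Gamma}$. So (16) gives $\|\exp_K\Gamma\|_{L^{s'}(\mu^{\otimes2})}\le e^{CK}$. By (1), (18) and Hölder's inequality,
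$$\mathbb E_v(Y_K-Y')^2\le Ce^{-2c\Lambda_2K+CK}\le e^{-K}$$
once $\Lambda_2$ is large.

Next, the product $\mathsf p(U(x))\,\mathsf p(U(x'))\exp_K(\Gamma)$ is a polynomial of degree $O(K)$ in $(a,a',R)$. On the polydisc of radius $\tau$ we have $|U|,|\Gamma|\le CK$, so the product is bounded by $e^{CK}$. By (1) and Lemma 5,
$$\mathbb E_v(Y'-\widehat Y)^2\le\tau^Je^{CK}\mathcal M(v).$$

For small $\tau$, independence gives $\mathbf E\mathcal M(v)\le(1+C_1\tau^2)^n\le e^{C_1K}$. So $\mathcal M(v)\le e^{(C_1+1)K}$ outside an exceptional set of $v$ of probability at most $e^{-K}$. By (3), we can choose $\Lambda_1$ so that
$$\mathbb E_v(\widehat Y-Y_K)^2\le4e^{-K}$$
for every nonexceptional $v\in S_\rho$.

**Conclusion.** Let
$$\mathcal B_v=\mathcal G_v\cap\{|\widehat Y/Y-1|>e^{-cK}\},$$
with $c$ from Lemma 4. Take a nonexceptional $v\in S_\rho$. If $\mathbb P_v(\mathcal G_v)<e^{-\rho n}$, then $\mathbb P_v(\mathcal B_v)<e^{-\rho n}$. Otherwise Lemmas 10 and 4 give $\mathbb P_v(\mathcal B_v)\le Ce^{-cK}$. Thus
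$$\mathbf E[\mathbf 1_{S_\rho}\mathbb P_v(\mathcal B_v)]\le Ce^{-cK}.$$

By Propositions 8 and 9, with probability at least $1-Cne^{-cK}$, the solution $v$ of Proposition 8 exists and satisfies $W\in\mathcal G_v\setminus\mathcal B_v$. Together with (17), this gives $|\widehat Z/Z-1|\le Ce^{-cK}$.

Finally, the algorithm knows $v$ only to within $e^{-n^2}$. The quantity $\widehat Y$ is a polynomial of degree $O(n)$ in $1/Q$ and the entries of $W$, $m$ and $v$. Its coefficients have total absolute value $e^{O(n\log n)}$, and these variables are $O(\sqrt n)$. So $\widehat Y$ is $e^{O(n\log n)}$-Lipschitz near $v$.

Also, $F(\tanh(h+v))$ is $\mathrm{poly}(n)$-Lipschitz near $v$, and $Y\ge e^{-2\rho n}$. Using the computed approximation to $v$ therefore adds relative error at most $e^{-n}$. This proves $(*)$, and hence Theorem 2. ∎
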